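\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}

\title{Restoration of uniqueness for mean curvature flow by noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
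\fbox{\begin{minipage}{14.5cm}
\textbf{Abstract.}
The level set formulation of mean curvature flow may fatten, in which case the evolving surface is not unique. Dirr, Luckhaus and Novaga, and Souganidis and Yip, studied special planar configurations in which a random forcing selects the evolution. We prove that an arbitrarily small noise prevents fattening almost surely, in every dimension and through all singularities. For a transport noise acting on all Fourier modes, this holds for every $\mathcal C^1$ initial hypersurface. For a white-in-time forcing of the normal velocity, it holds for every initial front satisfying a Wiener-type test, which covers cones, self-intersections and porous fractals. We show that this test is sharp, and that the front has locally finite area at each positive time. The starting point is that a drift pushing the front outwards can be hidden in the noise by a Girsanov transformation.
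\end{minipage}}
\end{center}

\tableofcontents

\section{Introduction}

Let $n\geq 2$ and let $D$ be either $\R^n$ or the flat torus $\T^n=(\R/2\pi\Z)^n$. This paper deals with random perturbations of the equation
\begin{equation}
\label{eq:mcf}
\partial_t u=F(\nabla u,\nabla^2u),\qquad F(p,X):=\tr(\Pi(p)X),\qquad \Pi(p):=I-\frac{p\otimes p}{|p|^2},
\end{equation}
which says that every level set of $u$ moves by mean curvature. To a solution $u$ we associate
\[
U_t:=\{u(t,\cdot)>0\},\qquad K_t:=\{u(t,\cdot)\geq 0\},\qquad \Gamma_t:=\{u(t,\cdot)=0\}.
\]
The sets $U_t$ and $K_t$ are the inner and the outer evolutions of the region bounded by the initial front $\Gamma_0$. Equation~\eqref{eq:mcf} has a unique global viscosity solution \cite{CGG,ES}. However, $\Gamma_t$ may develop an interior, and then $\partial U_t$ and $\partial K_t$ are two different continuations of the same surface. This is called \emph{fattening}. The question addressed here is whether a small noise removes it.

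In the first part of the paper, the surface is transported by a Brownian vector field. We prove that a regular initial surface almost surely never fattens. In the second part, a scalar white noise is added to the normal velocity. This noise also resolves singularities present at time zero, and we give a sharp condition on $\Gamma_0$ under which it does so.

We first review what is known about fattening and about stochastic curvature flows.

\subsection{Uniqueness and non-uniqueness for mean curvature flow}

The first examples of fattening, such as the figure eight \cite{ES}, start from singular fronts. Smoothness of the initial data does not help: there are smooth closed surfaces in $\R^3$ whose flow fattens after a singularity \cite{IW}. We refer to \cite{CDS} for the analysis near conical singularities.

Positive results are of two kinds. Some assume a geometric property, such as star-shapedness or mean convexity \cite{BSS}, or mean convexity near the singular points \cite{HW}. The others perturb the initial surface. For instance, at a given time all but countably many level sets of $u$ are Lebesgue-negligible, and much finer statements hold for generic data \cite{CCMS}. Results of the second kind say nothing about a prescribed front.

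\subsection{Random perturbations of the flow}

Two models of stochastic mean curvature flow are standard. In the first, the surface is moved by a random vector field which is white in time and smooth in space. Yip \cite{Yip} constructed weak evolutions, R\"oger and Weber \cite{RW} studied an Allen--Cahn approximation, and the case of graphs is treated in \cite{HRR}.

In the second, the outer normal velocity is $-H+\eps\dot W_t$, where $H$ is the mean curvature and $W$ is a real Brownian motion. Its level set equation was solved by Lions and Souganidis \cite{LS}. Dirr, Luckhaus and Novaga \cite{DLN} considered two circles brought into contact by a forcing term. They identified the limit $\eps\to0$ and obtained partial results for $\eps>0$. Souganidis and Yip \cite{SY} proved almost sure non-fattening for particular planar curves whose deterministic flow fattens. These two papers are the closest to ours, and their arguments use the geometry of the examples. To our knowledge, non-fattening for general initial fronts has remained open in both models.

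Our approach comes from the work of Marx \cite{Marx} on McKean--Vlasov equations. There, the noise is a Brownian vector field with Fourier amplitudes $f(k)$. Dividing the Fourier transform of a drift by $f$ turns that drift into a Cameron--Martin shift of the noise, and Girsanov's Theorem removes it. We use this inversion in the opposite direction. Our equation has no singular drift to remove. Instead we \emph{add} a small drift pushing the front outwards, chosen so that the inner evolution with the drift contains the outer evolution without it. Since the law of the noise hardly sees the drift, the inner and outer evolutions must agree.

Some other ingredients are also borrowed. Girsanov's Theorem was combined with a comparison principle by Gy\"ongy and Pardoux \cite{GP} to get pathwise uniqueness for SPDEs. Closing a small gap by a control of vanishing cost is the generalized coupling method of \cite{KS}, see also \cite{Han}. For singular initial fronts we use the reflection coupling \cite{LR}, in the spirit of the splitting condition for monotone Markov chains \cite{DF}.

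\subsection{Main results of this work}

We prove uniqueness in the following sense, which is stronger than the absence of fattening.

\begin{defin}
A random continuous function $u$ on $[0,\infty)\times D$ \emph{has a unique front} if:
\begin{itemize}
\item[(U1)] almost surely, $\Gamma_t$ has empty interior for every $t>0$;
\item[(U2)] almost surely, $\{u=0\}$ is the boundary of both $\{u>0\}$ and $\{u<0\}$ in $(0,\infty)\times D$;
\item[(U3)] for every $t>0$, almost surely, $\Gamma_t$ is Lebesgue-negligible and $\Gamma_t=\partial U_t=\partial K_t$.
\end{itemize}
\end{defin}

Property (U2) implies stability. If continuous functions $u^j$ converge locally uniformly to $u$, then every zero of $u$ at a positive time is a limit of zeros of $u^j$, because $u$ changes sign near it. Thus approximations of the initial front from inside and from outside lead to the same front in space-time.

\subsubsection{Restoration of uniqueness by a transport noise}

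Let $D=\T^n$. Let $w_k=w_k^{\Re}+iw_k^{\Im}$, $k\in\Z^n$, where all the $w_k^{\Re}$ and $w_k^{\Im}$ are independent standard Brownian motions in $\R^n$. Define the vector field
\begin{equation}
\label{eq:noise}
\xi(t,x):=\sum_{k\in\Z^n}f(k)\,\Re\big(e^{-ik\cdot x}w_k(t)\big),\qquad f>0,\qquad \sum_{k\in\Z^n}(1+|k|)^8f(k)^2<\infty.
\end{equation}
This is the periodic, $n$-dimensional analogue of the noise in \cite{Marx}. We consider
\begin{equation}
\label{eq:transport}
\dd u=F(\nabla u,\nabla^2u)\,\dd t-\nabla u\cdot\xi(\circ\,\dd t,x),\qquad u(0,\cdot)=u_0,
\end{equation}
in the pathwise sense described in Section~\ref{sec:construction}.

\begin{theo}
\label{th:transport}
Let $u_0\in\mathcal C^1(\T^n)$ satisfy $\nabla u_0\neq0$ on $\{u_0=0\}$. Then the solution of~\eqref{eq:transport} has a unique front.
\end{theo}

No assumption is made on the singularities formed later by the flow, and $f$ may be as small as we wish.

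\subsubsection{Restoration of uniqueness for singular initial fronts}

Let $D=\R^n$ and $\eps>0$. Let $\Gamma_0$ be a non-empty closed set whose complement is the disjoint union of two open sets $U_0$ and $V_0$, one of which may be empty. Let $u_0$ be equal to $\dist(\cdot,\Gamma_0)\wedge1$ on $U_0$, to $-(\dist(\cdot,\Gamma_0)\wedge1)$ on $V_0$ and to $0$ on $\Gamma_0$. We consider
\begin{equation}
\label{eq:normal}
\dd u=F(\nabla u,\nabla^2u)\,\dd t+\eps|\nabla u|\circ\dd W_t,\qquad u(0,\cdot)=u_0,
\end{equation}
in the sense of Section~\ref{sec:notion}. The thickness of $\Gamma_0$ at scale $\rho$ is measured by
\[
\Lambda(\rho):=\sup_{x\in\R^n}\dist\big(x,\{y:\dist(y,\Gamma_0)\geq\rho\}\big)\in[\rho,\infty].
\]
This is how far one may have to travel to find a ball of radius $\rho$ which misses $\Gamma_0$. We set
\[
\kappa:=1+\frac{2(n-1)}{\eps^2}.
\]

\begin{theo}
\label{th:normal}
\emph{(a)} Assume that
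\begin{equation}
\label{eq:wiener}
\sum_{j\geq1}\Big(\frac{2^{-j}}{\Lambda(2^{-j})}\Big)^{\kappa}=\infty.
\end{equation}
Then the solution of~\eqref{eq:normal} has a unique front. Moreover, for all $t,\delta>0$, all $x\in\R^n$ and all bounded open sets $O$,
\begin{equation}
\label{eq:size}
\PP[\dist(x,\Gamma_t)\leq\delta]\leq\sqrt{\frac2\pi}\,\frac{\delta}{\eps\sqrt t},\qquad
\EE\big[\mathcal H^{n-1}(\Gamma_t\cap O)\big]\leq\frac{C_n|O|}{\eps\sqrt t}.
\end{equation}

\emph{(b)} Let $r_j>0$ satisfy $r_j\to0$ and $\sum_j(2^{-j}/r_j)^\kappa<\infty$, and let $\eta>0$. There is a closed nowhere dense set $\Gamma_0$, with $\Lambda(2^{-j})\leq r_j$ for all large $j$, such that for $U_0=\emptyset$
\[
\PP\big[\Gamma_t=\R^n\text{ for all }t\geq\eta\big]\geq1-\eta.
\]
\end{theo}

Condition~\eqref{eq:wiener} holds for every $\eps>0$ when $\Gamma_0$ is porous, that is, when $\Lambda(\rho)\leq C\rho$ for small $\rho$. This includes finite unions of compact Lipschitz hypersurfaces, with arbitrary crossings and tangencies, cones over smooth closed submanifolds of the sphere, and the von Koch curve. For bounds of the form $\Lambda(\rho)\leq\rho|\log\rho|^\gamma$, the threshold is exactly $\gamma=1/\kappa$. The first constant in~\eqref{eq:size} is optimal, since the boundary of a half-space is translated by $\eps W_t$.

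\begin{rem}
By the Cameron--Martin Theorem, (U1)--(U3) remain true if a deterministic forcing $c(t)$, with $c\in L^2_{\rm loc}[0,\infty)$, is added to the normal velocity in Theorem~\ref{th:normal}(a). This covers forced flows such as the one in \cite{DLN}. We do not study the limit of vanishing noise. For the transport model, we make no claim about singular initial fronts or divergence-free noises.
\end{rem}

\paragraph{Organisation of the paper.}
Part~\ref{part:transport} sets up a coupling criterion common to both models and proves Theorem~\ref{th:transport}. Part~\ref{part:normal} contains the proof of Theorem~\ref{th:normal}.

\paragraph{Notations.}
We write $|O|$ for the Lebesgue measure and $\mathcal H^{n-1}$ for the Hausdorff measure. The letter $C$ denotes constants which may vary between occurrences. The space $\mathcal C$ is the space of continuous functions if $D=\T^n$, and of bounded Lipschitz functions if $D=\R^n$.

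\section{Regularization of the flow by a transport noise}
\label{part:transport}

We use the Cameron--Martin Theorem in the following form. Let $w$ be a finite or countable family of independent Brownian motions, and let $\ell$ be a deterministic path with $\ell(0)=0$ and $s^2:=\int_0^\infty|\dot\ell|^2\dd t<\infty$. Then $w$ and $w+\ell$ have equivalent laws. The likelihood ratio is that of two normal laws of unit variance whose means differ by $s$. Hence, for every measurable set $E$,
\begin{equation}
\label{eq:cm}
\big|\PP[w+\ell\in E]-\PP[w\in E]\big|\leq\frac{s}{\sqrt{2\pi}}.
\end{equation}

\subsection{Construction of the level set flow}
\label{sec:construction}

\subsubsection{Geometric equations}

We consider equations $\partial_tv=G(t,x,\nabla v,\nabla^2v)$ with
\begin{equation}
\label{eq:G}
G(t,x,p,X)=\tr\big(\Sigma\Sigma^{\top}(t,x,p)X\big)+B(t,x,p).
\end{equation}
The matrix $\Sigma$ and the scalar $B$ are continuous for $p\neq0$ and positively homogeneous in $p$, of degrees $0$ and $1$ respectively, and $\Sigma^\top p=0$. For $|p|=1$ and $t$ bounded, they are uniformly bounded and uniformly Lipschitz in $x$. If $D=\R^n$, they do not depend on $x$. Solutions are understood in the viscosity sense, with the semicontinuous envelopes of $G$ at $p=0$. The following facts are classical, see \cite{CGG,ES,GGIS} and \cite[Chapters 2--4]{Giga}.

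\begin{prop}
\label{prop:classical}
Let $G$ be as above and let $g$ be bounded and uniformly continuous.
\begin{itemize}
\item[(a)] If $v$ is a bounded upper semicontinuous subsolution, $v'$ is a bounded lower semicontinuous supersolution and $v(s,\cdot)\leq g\leq v'(s,\cdot)$, then $v\leq v'$ after time $s$.
\item[(b)] There is a unique bounded continuous solution with $v(s,\cdot)=g$. On $\T^n$, it depends continuously on $(\Sigma,B)$ for the locally uniform convergence on $\{|p|=1\}$.
\item[(c)] If $v$ is a subsolution (resp.\ supersolution) in an open set and $\theta$ is continuous and non-decreasing, then $\theta\circ v$ is a subsolution (resp.\ supersolution) in that set.
\end{itemize}
\end{prop}

We call \emph{geometric evolution} a family of maps $S_{s,t}:\mathcal C\to\mathcal C$, $0\leq s\leq t$, such that:
\begin{itemize}
\item[(S1)] $g\leq g'$ implies $S_{s,t}g\leq S_{s,t}g'$;
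\item[(S2)] $S_{s,t}(\theta\circ g)=\theta\circ S_{s,t}g$ for every non-decreasing Lipschitz function $\theta$;
\item[(S3)] $S_{s,s}=\id$, $S_{r,t}=S_{s,t}S_{r,s}$, and $(t,x)\mapsto S_{s,t}g(x)$ is continuous.
\end{itemize}

\subsubsection{Pathwise solution of the transport model}

Let $\phi$ solve $\dd\phi_t(x)=\xi(\dd t,\phi_t(x))$, $\phi_0=\id$. The It\^o and Stratonovich forms coincide, because the corrections due to the sine and cosine parts of each mode cancel. By~\eqref{eq:noise}, the spatial covariance of $\xi$ is of class $\mathcal C^8$. Therefore $\phi$ has a version which is a continuous path of $\mathcal C^3$-diffeomorphisms of $\T^n$ \cite[Theorem 4.6.5]{Kunita}.

As usual for a transport noise, we define the solution of~\eqref{eq:transport} through the change of unknown $v(t,y)=u(t,\phi_t(y))$, which removes the stochastic term. Let $\psi_t:=\phi_t^{-1}$ and let $A(t,y)$ be the Jacobian matrix of $\psi_t$ at $\phi_t(y)$. By the chain rule, the equation for $v$ is $\partial_tv=G_\phi(t,y,\nabla v,\nabla^2v)$, where $G_\phi$ is given by~\eqref{eq:G} with
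\begin{equation}
\label{eq:coeff}
\Sigma=A\,\Pi(A^\top p),\qquad B=\sum_{i=1}^np_i\tr\big(\Pi(A^\top p)\,\nabla^2\psi^i_t(\phi_t(y))\big).
\end{equation}
These coefficients satisfy the assumptions of Proposition~\ref{prop:classical} for any continuous path $\phi$ of $\mathcal C^3$-diffeomorphisms. We set
\[
S^\phi_{s,t}g:=v(t,\cdot)\circ\phi_t^{-1},
\]
where $v$ is the solution with $v(s,\cdot)=g\circ\phi_s$. Then $S^\phi$ is a geometric evolution. The solution of~\eqref{eq:transport} is $u(t):=S^\phi_{0,t}u_0$. By Proposition~\ref{prop:classical}(b), it is a measurable function of $\phi$.

A time-independent $\mathcal C^3$ change of variable maps test functions to test functions. Consequently, for any $\mathcal C^3$-diffeomorphism $\chi$,
\begin{equation}
\label{eq:relabel}
\phi'_t=\phi_t\circ\chi\ \text{ for all }t\geq s\quad\Longrightarrow\quad S^{\phi'}_{s,t}=S^\phi_{s,t}\ \text{ for all }t\geq s.
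\end{equation}

\subsection{A coupling criterion for uniqueness of the front}

In this section, $D$ is either $\R^n$ or $\T^n$. We first check that a strict ordering of two fronts persists.

\begin{lemma}
\label{lem:order}
Let $S$ be a geometric evolution and let $g,g'\in\mathcal C$ satisfy $\inf_D\max(-g,g')>0$. Then $\{S_{s,t}g\geq0\}\subset\{S_{s,t}g'>0\}$ for all $t\geq s$.
\end{lemma}

\begin{proof}
Let $m>0$ be the infimum and let $M:=\|g'\|_\infty$. Let $\theta$ be equal to $-M$ on $(-\infty,-m]$, equal to $m$ on $[0,\infty)$, and affine in between. At each point, either $g\leq-m$ or $g'\geq m$. In both cases $\theta(g)\leq g'$. By (S1) and (S2), $\theta(S_{s,t}g)\leq S_{s,t}g'$, and the claim follows since $\theta=m$ on $[0,\infty)$.
\end{proof}

On the torus, the assumption of the lemma is equivalent to $\{g\geq0\}\subset\{g'>0\}$, by compactness.

\begin{prop}
\label{prop:criterion}
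Let $u(t)=S_{0,t}u_0$, where $S$ is a random geometric evolution. Assume that for all $t_0,\eta>0$ there is a random continuous function $u'$, on the same probability space, such that:
\begin{itemize}
\item[(i)] $|\PP[u'\in E]-\PP[u\in E]|\leq\eta$ for every Borel subset $E$ of the space of continuous functions on $[0,\infty)\times D$;
\item[(ii)] with probability at least $1-\eta$, $\{u(t)\geq0\}\subset\{u'(t)>0\}$ for all $t\geq t_0$.
\end{itemize}
Then $u$ has a unique front.
\end{prop}

\begin{proof}
Let $Q$ be a non-empty compact subset of $(0,\infty)\times D$, and choose $t_0>0$ with $Q\subset[t_0,\infty)\times D$. On the event in (ii), $\max_Qu\geq0$ implies $\max_Qu'>0$. Hence
\[
\PP[\max\nolimits_Qu\geq0]\leq\PP[\max\nolimits_Qu'>0]+\eta\leq\PP[\max\nolimits_Qu>0]+2\eta.
\]
The same holds with the minimum in place of the maximum. Since $\eta$ is arbitrary,
\begin{equation}
\label{eq:extrema}
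\PP[\max\nolimits_Qu=0]=\PP[\min\nolimits_Qu=0]=0.
\end{equation}

Suppose that a zero of $u$ at a positive time is not a limit of points where $u>0$. Then it lies in a closed space-time box $Q$ with rational vertices on which $u\leq0$, so that $\max_Qu=0$. By~\eqref{eq:extrema}, this almost surely does not occur. The same argument applies to $\{u<0\}$, and (U2) follows. Using boxes contained in $\{t\}\times D$, we get $\Gamma_t=\partial U_t=\partial K_t$ almost surely. Taking for $Q$ a single point gives $\PP[u(t,x)=0]=0$, so $\EE|\Gamma_t|=0$ by Fubini's Theorem. This proves (U3).

It remains to prove (U1). Suppose that, for some $s>0$, $u(s)$ vanishes on an open ball centered at $x_0$. Let $g\in\mathcal C$ vanish outside this ball and satisfy $g(x_0)=2$. Let $\theta$ be equal to $-\|u(s)\|_\infty$ on $(-\infty,0]$, equal to $0$ on $[1,\infty)$, and affine in between. Then $\theta(g)\leq u(s)\leq-\theta(g)$. We apply (S1), and (S2) with the non-decreasing functions $\theta$ and $a\mapsto-\theta(-a)$. This gives, for $t\geq s$,
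\[
\theta(S_{s,t}g)\leq u(t)\leq-\theta\big(-S_{s,t}(-g)\big).
\]
By (S3), both bounds vanish for $(t,x)$ close to $(s,x_0)$. Thus $u$ vanishes at a point with rational coordinates and positive time. By~\eqref{eq:extrema}, this has probability zero.
\end{proof}

\subsection{Uniqueness of the front for regular initial data}

We now prove Theorem~\ref{th:transport}. The proof compares two scales. During a short time $\tau$, curvature moves a $\mathcal C^1$ front by $o(\sqrt\tau)$. A drift which moves it by $\delta\sqrt\tau$ has a Cameron--Martin norm of order $\delta$ only.

\subsubsection{Inversion of the noise}

Let $b(x)=\sum_k\Re(e^{-ik\cdot x}c_k)$ be a vector field, where only finitely many $c_k\in\mathbb C^n$ are non-zero. Following \cite{Marx}, we set $h_k:=c_k/f(k)$ and $\|h\|^2:=\sum_k|h_k|^2$. Given $\delta,\tau>0$, let
\begin{equation}
\label{eq:shift}
\lambda:=\delta/\sqrt\tau,\qquad w_k'(t):=w_k(t)+\lambda\,(t\wedge\tau)\,h_k.
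\end{equation}
The laws of $w$ and $w'$ are equivalent. We may therefore define $\phi'$ by applying to $w'$ the measurable map which sends $w$ to $\phi$.

\begin{lemma}
\label{lem:shift}
For every measurable set $E$, $|\PP[\phi'\in E]-\PP[\phi\in E]|\leq\delta\|h\|$. Moreover, almost surely $\phi'_t=\phi_t\circ\chi_{t\wedge\tau}$ for all $t\geq0$, where
\begin{equation}
\label{eq:chi}
\partial_t\chi_t=\lambda\,\beta_t\circ\chi_t,\qquad\chi_0=\id,\qquad\beta_t(y):=(\nabla\phi_t(y))^{-1}\,b(\phi_t(y)).
\end{equation}
\end{lemma}

\begin{proof}
The shift in~\eqref{eq:shift} has Cameron--Martin norm $\lambda\sqrt\tau\|h\|=\delta\|h\|$, so the first claim follows from~\eqref{eq:cm}. Replacing $w$ by $w'$ in~\eqref{eq:noise} adds $\lambda(t\wedge\tau)b(x)$ to $\xi(t,x)$. By Girsanov's Theorem, $\phi'(x)$ therefore solves
\[
\dd X_t=\xi(\dd t,X_t)+\lambda\mathbf 1_{\{t\leq\tau\}}b(X_t)\,\dd t,\qquad X_0=x.
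\]
The process $\chi_{t\wedge\tau}(x)$ is adapted and has finite variation. By the It\^o--Wentzell formula \cite[Theorem 3.3.1]{Kunita}, $\phi_t(\chi_{t\wedge\tau}(x))$ solves the same equation. The coefficients are Lipschitz, so the two processes coincide for each $x$, and then for all $x$ by continuity.
\end{proof}

\subsubsection{Short-time displacement of the front}

\begin{lemma}
\label{lem:barrier}
Let $u_0\in\mathcal C^1(\T^n)$. There are $c_0>0$ and a function $e$, with $e(\tau)\to0$ as $\tau\to0$, such that the following holds for every continuous path $\phi$ of $\mathcal C^3$-diffeomorphisms with $\phi_0=\id$. If $\sup_{t\leq\tau}\|\phi_t-\id\|_{\mathcal C^2}\leq c_0$, then
\[
\big\|(S^\phi_{0,\tau}u_0)\circ\phi_\tau-u_0\big\|_\infty\leq e(\tau)\sqrt\tau.
\]
\end{lemma}

\begin{proof}
If $c_0$ is small enough, \eqref{eq:coeff} gives $|G_\phi(t,y,p,X)|\leq C(|p|+|X|)$ for $t\leq\tau$, with $C$ depending only on $n$. Let $\omega$ be the modulus of continuity of $\nabla u_0$. Let $g_\rho$ be the convolution of $u_0$ with a smooth even probability density at scale $\rho$. Then
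\[
|g_\rho-u_0|\leq\rho\,\omega(\rho),\qquad|\nabla g_\rho|\leq\|\nabla u_0\|_\infty,\qquad|\nabla^2g_\rho|\leq C\omega(\rho)/\rho.
\]
Hence the functions
\[
g_\rho\pm\Big(\rho\,\omega(\rho)+Ct\big(\|\nabla u_0\|_\infty+\omega(\rho)/\rho\big)\Big)
\]
are a supersolution and a subsolution on $[0,\tau]$, lying above and below $u_0$ at time $0$. We take $\rho=\sqrt\tau$ and apply Proposition~\ref{prop:classical}(a). The result follows with $e(\tau)=C(\omega(\sqrt\tau)+\sqrt\tau\|\nabla u_0\|_\infty)$.
\end{proof}

\begin{proof}[Proof (Theorem~\ref{th:transport})]
Fix $t_0,\eta>0$. We check the assumptions of Proposition~\ref{prop:criterion}.

\emph{Step 1: choice of the drift.} By compactness, there is $\zeta>0$ such that $\nabla u_0$ does not vanish on $Z:=\{|u_0|\leq\zeta\}$. Approximating a large multiple of $-\nabla u_0$ uniformly by trigonometric polynomials, we find a field $b$ as above with $b\cdot\nabla u_0\leq-2$ on $Z$. Choose $\delta>0$ with $\delta\|h\|\leq\eta/2$. For $\tau\leq t_0$, let $\phi'$ be as in Lemma~\ref{lem:shift} and let $u'(t):=S^{\phi'}_{0,t}u_0$. Assumption (i) holds by that lemma.

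Let $C_1:=1+\|b\cdot\nabla u_0\|_\infty$. Let $\Omega_\tau$ be the event that, for all $t\leq\tau$,
\[
\|\phi_t-\id\|_{\mathcal C^2}\leq c_0,\qquad\|\phi'_t-\id\|_{\mathcal C^2}\leq c_0,\qquad\|(\beta_t-b)\cdot\nabla u_0\|_\infty\leq1.
\]
By continuity of $\phi$, the first and third conditions hold with probability tending to one as $\tau\to0$. By Lemma~\ref{lem:shift}, the probabilities of the first two conditions differ by at most $\eta/2$. We can therefore fix $\tau\leq t_0$ such that
\[
\PP[\Omega_\tau]\geq1-\eta,\qquad e(\tau)<\delta/2,\qquad(e(\tau)+C_1\delta)\sqrt\tau\leq\zeta.
\]

\emph{Step 2: ordering at time $\tau$.} We work on $\Omega_\tau$ and write $e=e(\tau)$. Suppose that there is a point $z$ with $u(\tau,z)\geq0$ and $u'(\tau,z)\leq0$. Write $z=\phi_\tau(y)=\phi'_\tau(y')$, so that $y=\chi_\tau(y')$. Lemma~\ref{lem:barrier}, applied to $\phi$ and to $\phi'$, gives
\begin{equation}
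\label{eq:ends}
u_0(y)\geq-e\sqrt\tau,\qquad u_0(y')\leq e\sqrt\tau.
\end{equation}
Consider $q(t):=u_0(\chi_t(y'))$, which goes from $q(0)=u_0(y')$ to $q(\tau)=u_0(y)$. By~\eqref{eq:chi},
\[
\dot q(t)=\lambda\,(\beta_t\cdot\nabla u_0)(\chi_t(y')),
\]
so $|\dot q|\leq C_1\lambda$. Together with~\eqref{eq:ends}, this yields $|q|\leq(e+C_1\delta)\sqrt\tau\leq\zeta$ on $[0,\tau]$. The curve $\chi_t(y')$ thus stays in $Z$, where $\beta_t\cdot\nabla u_0\leq-1$. It follows that
\[
u_0(y)\leq u_0(y')-\lambda\tau\leq(e-\delta)\sqrt\tau<-e\sqrt\tau,
\]
which contradicts~\eqref{eq:ends}. Hence $\{u(\tau)\geq0\}\subset\{u'(\tau)>0\}$ on $\Omega_\tau$.

\emph{Step 3: ordering at later times.} For $t\geq\tau$ we have $\phi'_t=\phi_t\circ\chi_\tau$, and $\chi_\tau=\phi_\tau^{-1}\circ\phi'_\tau$ is a $\mathcal C^3$-diffeomorphism. By~\eqref{eq:relabel}, $u'(t)=S^\phi_{\tau,t}u'(\tau)$, while $u(t)=S^\phi_{\tau,t}u(\tau)$. Lemma~\ref{lem:order} gives assumption (ii), and the theorem follows.
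\end{proof}

\section{A sharp class of admissible initial fronts}
\label{part:normal}

We turn to equation~\eqref{eq:normal} on $\R^n$. Near a singular point of $\Gamma_0$, the gap between $U_\tau$ and $K_\tau$ is not known a priori to be $o(\sqrt\tau)$, so a single small shift is no longer enough. We replace it by one attempt to order the fronts at each dyadic scale. The Cameron--Martin shift is then used to estimate the size of the front.

\subsection{Definition of the notion of solution}
\label{sec:notion}

\subsubsection{Dependence on the forcing}

For $w\in\mathcal C^1[0,\infty)$ with $w(0)=0$, let $S^w_{s,t}$ be the solution operator of
\begin{equation}
\label{eq:forced}
\partial_tv=F(\nabla v,\nabla^2v)+\dot w(t)|\nabla v|,
\end{equation}
and write $S^w_t:=S^w_{0,t}$. By Proposition~\ref{prop:classical} and translation invariance, $S^w_{s,t}$ is a contraction for the supremum norm and does not increase Lipschitz constants. It is a geometric evolution, it depends only on the increments of $w$ on $[s,t]$, and
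\begin{equation}
\label{eq:reflect}
S^{-w}_t(-g)=-S^w_tg.
\end{equation}
For $r\geq0$, let $g^{[r]}(x):=\max_{|z-x|\leq r}g(z)$. The next lemma is a standard sup-convolution argument.

\begin{lemma}
\label{lem:dilation}
Let $w,r$ be of class $\mathcal C^1$, with $w(0)=0$ and $r>0$ on $[0,T]$. For $g\in\mathcal C$ and $t\leq T$,
\begin{equation}
\label{eq:dilation}
(S^w_tg)^{[r(t)]}\leq S_t^{\,w+r-r(0)}\big(g^{[r(0)]}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $v(t):=S^w_tg$ and $\bar v(t):=v(t)^{[r(t)]}$. By comparison, it is enough to show that $\bar v$ is a subsolution of~\eqref{eq:forced} with $w+r$ in place of $w$.

Let a smooth function $\varphi$ touch $\bar v$ from above at $(t_1,x_1)$, and let $p$ and $X$ be its spatial gradient and Hessian there. Choose $\nu$ with $|\nu|\leq1$ and $\bar v(t_1,x_1)=v(t_1,z_1)$, where $z_1:=x_1+r(t_1)\nu$. On the closed ball of center $z_1$ and radius $r(t_1)$, we have $\bar v(t_1,\cdot)\geq v(t_1,z_1)$. Hence the restriction of $\varphi(t_1,\cdot)$ to this ball has a local minimum at $x_1$. Therefore either $p=0$ or $\nu=p/|p|$, and in both cases $\nu\cdot p=|p|$.

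The function $(t,z)\mapsto\varphi(t,z-r(t)\nu)$ touches $v$ from above at $(t_1,z_1)$. Since $v$ is a subsolution,
\[
\partial_t\varphi(t_1,x_1)-\dot r(t_1)|p|\leq F^*(p,X)+\dot w(t_1)|p|,
\]
where $F^*$ is the upper semicontinuous envelope of $F$. This is the required inequality.
\end{proof}

Let $w,w'$ be two $\mathcal C^1$ paths starting from $0$, let $\delta>\sup_{[0,T]}|w-w'|$, and let $g$ be $L$-Lipschitz. Applying~\eqref{eq:dilation} with $r=\delta+w'-w$ gives $S^w_tg\leq S^{w'}_tg+L\delta$. By symmetry,
\begin{equation}
\label{eq:lip}
\sup_{t\leq T}\|S^w_tg-S^{w'}_tg\|_\infty\leq L\sup_{[0,T]}|w-w'|.
\end{equation}
Thus $S^w$ extends by continuity to all continuous paths $w$ with $w(0)=0$. All the properties listed above pass to the limit. So do~\eqref{eq:lip} and~\eqref{eq:dilation}, the latter for every continuous $r\geq0$.

The solution of~\eqref{eq:normal} is defined by $u(t):=S^{\eps W}_tu_0$. As in \cite{LS}, it is the limit of the solutions driven by any smooth approximation of $W$. Note that $u_0$ is $1$-Lipschitz, since a segment joining $U_0$ to $V_0$ meets $\Gamma_0$.

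\subsubsection{Evolution of balls}

For a continuous path $w$ and $a>0$, let $R$ be the solution of
\begin{equation}
\label{eq:radius}
R_t=a+w(t)-\int_0^t\frac{n-1}{R_s}\,\dd s
\end{equation}
up to the first time $\sigma$ at which it reaches $0$. If $w$ is $\mathcal C^1$, the function $c(t,x):=R_t-|x-y|$ satisfies, for $x\neq y$ and $t<\sigma$,
\[
\partial_tc-F(\nabla c,\nabla^2c)-\dot w|\nabla c|=\frac{n-1}{|x-y|}-\frac{n-1}{R_t}.
\]
No smooth function touches $c$ from below at $x=y$. Hence
\begin{equation}
\label{eq:cone}
c\text{ is a subsolution of~\eqref{eq:forced} in }\{c<0\}\text{ and a supersolution in }\{c>0\}.
\end{equation}

\begin{lemma}
\label{lem:ball}
Let $w$ be continuous. Let $g\in\mathcal C$ be $1$-Lipschitz, with $g\geq m$ on the closed ball of center $y$ and radius $a$. Then $S^w_tg(x)\geq m$ whenever $t<\sigma$ and $|x-y|\leq R_t$.
\end{lemma}

\begin{proof}
Assume first that $w$ is $\mathcal C^1$. Let $M>0$ satisfy $g\geq m-M$, let $\delta>0$, and set
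\[
\theta(s):=m-\delta+\max\big(\min(s+\delta,0),-M\big).
\]
This function is constant on $[-\delta,\infty)$. By~\eqref{eq:cone} and Proposition~\ref{prop:classical}(c), $\theta\circ c$ is a bounded subsolution on all of $\R^n$. It lies below $g$ at time $0$, because $g$ is $1$-Lipschitz. Thus $S^w_tg\geq m-\delta$ on $\{c\geq0\}$, and we let $\delta\to0$.

In the general case, we approximate $w$ uniformly by smooth paths. The radii converge locally uniformly on $[0,\sigma)$ by Gronwall's Lemma, and the solutions converge by~\eqref{eq:lip}.
\end{proof}

We need three more properties of~\eqref{eq:radius}.
\begin{itemize}
\item[(R1)] For two solutions driven by the same path, the larger one minus the smaller one is non-decreasing until the smaller one reaches $0$. This holds because $-1/R$ is increasing in $R$.
\item[(R2)] If $w=-\eps W$, then $\sigma$ has the law of $a^2/(2\eps^2Y)$, where $Y$ is a Gamma variable of parameter $\kappa/2$. Indeed, $R/\eps$ is a Bessel process of dimension $2-\kappa$, whose hitting time of $0$ has this law \cite{GY}. In particular,
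\[
\PP[\sigma>t]\leq C(a^2/t)^{\kappa/2}.
\]
\item[(R3)] If $w=-\eps W$ and $L>a$, then $R$ reaches $L$ before time $\sigma$ with probability $(a/L)^\kappa$. Indeed, $R^\kappa$ is a local martingale by It\^o's formula.
\end{itemize}

\subsection{Uniqueness of the front when the series diverges}

\begin{proof}[Proof (Theorem~\ref{th:normal}(a), uniqueness part)]
Fix $t_0,\eta>0$. For $j\geq1$, set $a_j:=2^{-j-1}$ and $L_j:=2\Lambda(2^{-j})$. Let $R^j$ solve~\eqref{eq:radius} with $a=a_j$ and $w=-\eps W$, and let $\sigma_j$ be its extinction time. Let $T_j$ be the first time before $\sigma_j$ at which $R^j=L_j$, with $T_j=\infty$ if there is no such time. We denote by $(\mathcal F_t)$ the filtration of $W$.

\emph{Step 1: one of the attempts succeeds.} By (R1), $\sigma_{j+1}<\sigma_j$ and
\[
R^j_{\sigma_{j+1}}\geq a_j-a_{j+1}=a_j/2.
\]
By the strong Markov property and (R3),
\[
\PP[T_j<\infty\mid\mathcal F_{\sigma_{j+1}}]\geq q_j:=\Big(\frac{a_j}{2L_j}\Big)^\kappa.
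\]
This is also true on $\{T_j\leq\sigma_{j+1}\}$, where the left-hand side equals one.

For $j_0<N$, consider the stopping time $T:=\min_{j_0\leq j\leq N}T_j$. For $i>j$, the event $\{T_i=\infty\}$ belongs to $\mathcal F_{\sigma_i}\subset\mathcal F_{\sigma_{j+1}}$. Conditioning successively, we get
\[
\PP[T=\infty]\leq\prod_{j=j_0}^N(1-q_j).
\]
Moreover, $T\leq\sigma_{j_0}$ on $\{T<\infty\}$. By (R2), we can choose $j_0$ with $\PP[\sigma_{j_0}>t_0]\leq\eta/2$. By~\eqref{eq:wiener}, $\sum_jq_j=\infty$, so we can then choose $N$ such that the product is at most $\eta/2$. Hence $\PP[T\leq t_0]\geq1-\eta$.

\emph{Step 2: the coupling.} Let $W'_t:=-W_t$ for $t\leq T$ and $W'_t:=W_t-2W_T$ for $t>T$. By the reflection principle, $W'$ is a Brownian motion. Thus $u'(t):=S^{\eps W'}_tu_0$ has the same law as $u$.

Assume that $T=T_j<\infty$, and let $x\in\R^n$. By definition of $\Lambda$, there is a point $y$ with $|x-y|\leq L_j$ and $\dist(y,\Gamma_0)\geq2a_j$. On the closed ball of center $y$ and radius $a_j$, we have either $u_0\geq a_j$ everywhere or $-u_0\geq a_j$ everywhere. Recall that $R^j_T=L_j$.

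In the first case, Lemma~\ref{lem:ball} gives
\[
u'(T,x)=S^{-\eps W}_Tu_0(x)\geq a_j.
\]
In the second case, the same lemma and~\eqref{eq:reflect} give
\[
-u(T,x)=S^{-\eps W}_T(-u_0)(x)\geq a_j.
\]
Therefore $\max(-u(T),u'(T))\geq a_j$ on $\R^n$.

After time $T$, the paths $W$ and $W'$ have the same increments. By Lemma~\ref{lem:order}, $\{u(t)\geq0\}\subset\{u'(t)>0\}$ for all $t\geq T$. We conclude by Proposition~\ref{prop:criterion}.
\end{proof}

\subsection{Size of the front}

\begin{proof}[Proof (Theorem~\ref{th:normal}(a), estimates~\eqref{eq:size})]
Fix $t,\delta>0$ and $x\in\R^n$. Let $\mathcal B$ be the closed ball of center $x$ and radius $\delta$, and let $r(s):=\delta(s\wedge t)/t$. By~\eqref{eq:dilation} and~\eqref{eq:reflect},
\[
\max_{\mathcal B}u(t)\leq S^{\eps W+r}_tu_0(x),\qquad\min_{\mathcal B}u(t)\geq S^{\eps W-r}_tu_0(x).
\]
The path $r/\eps$ has Cameron--Martin norm $\delta/(\eps\sqrt t)$. Hence~\eqref{eq:cm} yields
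\begin{align*}
\PP[\max\nolimits_{\mathcal B}u(t)\geq0]&\leq\PP[u(t,x)\geq0]+\frac{\delta}{\eps\sqrt{2\pi t}},\\
\PP[\min\nolimits_{\mathcal B}u(t)>0]&\geq\PP[u(t,x)>0]-\frac{\delta}{\eps\sqrt{2\pi t}}.
\end{align*}
The second event on the left is contained in the first, and their difference contains the event $\{\Gamma_t\cap\mathcal B\neq\emptyset\}$. Since $\PP[u(t,x)=0]=0$ by~\eqref{eq:extrema}, the first estimate follows by subtraction.

Let $O_\delta:=\{x\in O:\dist(x,\Gamma_t)\leq\delta\}$. By Fubini's Theorem,
\[
\EE|O_\delta|\leq\frac{\delta|O|}{\eps\sqrt t}.
\]
Let $Q\subset O$ be compact and take a maximal $\delta$-separated subset of $\Gamma_t\cap Q$. The closed balls of radius $\delta$ around its points cover $\Gamma_t\cap Q$. The open balls of radius $\delta/2$ are disjoint and, for small $\delta$, contained in $O_\delta$. So there are at most $C_n\delta^{-n}|O_\delta|$ such points. Taking $\delta=1/m$ and then the supremum over $Q$, we obtain
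\[
\mathcal H^{n-1}(\Gamma_t\cap O)\leq C_n\liminf_{m\to\infty}m|O_{1/m}|.
\]
Fatou's Lemma gives the second estimate.
\end{proof}

\subsection{Fattening when the series converges}

We take for $V_0$ a dense union of small holes. With high probability, every hole closes before it can reach another one. The next lemma estimates how far the noise moves during the life of a hole.

\begin{lemma}
\label{lem:tail}
Let $\sigma$ be the extinction time of~\eqref{eq:radius} with $w=-\eps W$. There is $C=C(n,\eps)$ such that, for all $a,r>0$,
\[
\PP\big[\max\nolimits_{[0,\sigma]}|w|\geq r\big]\leq C(a/r)^\kappa.
\]
\end{lemma}

\begin{proof}
Let $p:=\kappa+1$. By the Markov and Burkholder--Davis--Gundy inequalities, the probability is at most
\[
\PP[\sigma>r^2]+Cr^{-p}\,\EE\big[(\sigma\wedge r^2)^{p/2}\big].
\]
By (R2), the first term is at most $C(a/r)^\kappa$, and
\[
\EE\big[(\sigma\wedge r^2)^{p/2}\big]\leq C\int_0^{r^2}t^{p/2-1}(a^2/t)^{\kappa/2}\,\dd t\leq Ca^\kappa r^{p-\kappa}.\qedhere
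\]
\end{proof}

\begin{proof}[Proof (Theorem~\ref{th:normal}(b))]
Let $\rho_j:=2^{-j}$ and $w:=-\eps W$. In this proof, $R^j$ is the solution of~\eqref{eq:radius} with $a=\rho_j$, and $\sigma_j$ is its extinction time. Consider the event
\[
\Omega_0:=\{\sigma_{j_0}\leq\eta\}\cap\bigcap_{j\geq j_0}\big\{\max\nolimits_{[0,\sigma_j]}w\leq r_j/8\big\}.
\]
By (R2), Lemma~\ref{lem:tail} and the convergence of the series, we can fix $j_0\geq1$ such that $\PP[\Omega_0]\geq1-\eta$ and $\rho_j\leq r_j/16$ for all $j\geq j_0$.

\emph{Step 1: construction of the front.} We define sets $Y_j$, $j\geq j_0$, by induction. The holes of generation $j$ are the open balls of radius $\rho_j$ centered on $Y_j$. We take for $Y_j$ a maximal set of points which are at distance at least $r_j/2$ from each other and from all holes of earlier generations. A hole of generation $j$ is then at distance at least $r_j/2-2\rho_j\geq3r_j/8$ from any other hole of generation at most $j$.

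Let $V_0$ be the union of all holes, $U_0:=\emptyset$ and $\Gamma_0:=\R^n\setminus V_0$. By maximality, every point is within $r_j/2$ of $Y_j$ or of an earlier hole. Earlier holes have radius larger than $\rho_j$, so
\[
\Lambda(\rho_j)\leq r_j/2+\rho_j\leq r_j.
\]
Since $r_j\to0$, the set $\Gamma_0$ is nowhere dense. Finally,
\[
-u_0(x)=\sum_{j\geq j_0}\sum_{y\in Y_j}(\rho_j-|x-y|)_+.
\]

\emph{Step 2: the holes do not meet.} We work on $\Omega_0$ and set $T:=\sigma_{j_0}$. If $j_0\leq i\leq j$ and $t\leq\sigma_j$, then $t\leq\sigma_i$ by (R1), and~\eqref{eq:radius} gives $R^i_t\leq\rho_i+r_j/8$. Hence, up to time $\sigma_j$, each ball of radius $R^j_t$ centered on $Y_j$ stays at distance at least $r_j/8$ from every other evolving ball of generation at most $j$.

\emph{Step 3: a supersolution.} Let $\delta>0$, and let $\widetilde w$ be a smooth path with $\widetilde w(0)=0$ and $|\widetilde w-w|<\delta$ on $[0,T]$. For the finitely many $j\geq j_0$ with $\rho_j>\delta$, let $\widetilde R^j$ solve~\eqref{eq:radius} with $a=\rho_j-\delta$ and forcing $\widetilde w$. We set $\widetilde R^j=0$ after its extinction. While both radii are positive,
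\[
R^j_t-\widetilde R^j_t=\delta+w(t)-\widetilde w(t)+(n-1)\int_0^t\Big(\frac1{\widetilde R^j_s}-\frac1{R^j_s}\Big)\dd s.
\]
The right-hand side would be positive at a first meeting time, so there is none. Thus $\widetilde R^j\leq R^j$, and $\widetilde R^j$ reaches $0$ no later than $\sigma_j\leq T$. Define
\[
\Psi(t,x):=2\delta+\sum_{j\geq j_0,\ \rho_j>\delta}\ \sum_{y\in Y_j}\big(\widetilde R^j_t-\delta-|x-y|\big)_+.
\]
Each term of the sum is a non-decreasing function of the cone $c=\widetilde R^j_t-|x-y|$, and it vanishes where $c\leq\delta$. By~\eqref{eq:cone} and Proposition~\ref{prop:classical}(c), each term is a supersolution of~\eqref{eq:forced} with forcing $\widetilde w$. By Step 2, their supports are disjoint and form a locally finite family. Hence $\Psi$ is a bounded continuous supersolution on $[0,T]\times\R^n$. It satisfies $\Psi(0,\cdot)\geq-u_0$ and $\Psi(T,\cdot)=2\delta$.

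By~\eqref{eq:reflect}, \eqref{eq:lip} and comparison,
\[
-u(T)=S^w_T(-u_0)\leq S^{\widetilde w}_T(-u_0)+\delta\leq3\delta.
\]
Letting $\delta\to0$ gives $u(T)\geq0$. Since $u_0\leq0$, we also have $u\leq0$. Therefore $u(T)\equiv0$, and $u(t)\equiv0$ for all $t\geq T$. As $T\leq\eta$ on $\Omega_0$, this completes the proof.
\end{proof}

\end{document}
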